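\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title{On the minimax rate in Darcy's problem under $L^p$-loss for all $1\leq p\leq\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider recovery of the coefficient $f$ in $\nabla\cdot(f\nabla u)=g$ from an observation of $u$ in Gaussian white noise, in dimension $d\geq2$ and with a positive source $g.$ For coefficients of Sobolev smoothness $\beta,$ the known $L^2$-rate is $n^{-(\beta-1)/(2\beta+d+2)}.$ We show that it is not optimal and that the minimax rate is $(n/\log n)^{-\beta/(2\beta+d+3)}.$ Over H\"older balls we determine the minimax rate under every $L^p$-loss. It equals $n^{-\beta/(2\beta+d+3)}$ for $p<2+(d+3)/\beta.$ For larger $p$ it is slower, because of the critical points of $u.$ The right amount of smoothing at a point depends on the loss and on the size of $\nabla u$ there. We avoid choosing it by truncating the increments between plug-in estimators on successive resolution levels. With a data-driven truncation level, one estimator attains all the H\"older rates without knowledge of $\beta.$
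\end{abstract}

\section{Introduction}

Let $\mO\subset\R^d,$ $d\geq2,$ be a bounded domain with smooth boundary and let $g\in C^\infty(\overline\mO)$ be known and strictly positive. For a positive coefficient $f,$ denote by $u_f$ the solution of
\begin{align}
\nabla\cdot(f\nabla u)=g\ \text{ in }\mO,\qquad u=0\ \text{ on }\partial\mO. \label{eq.pde}
\end{align}
The data are
\begin{align}
dY(x)=u_f(x)\,dx+n^{-1/2}dW(x),\quad x\in\mO, \label{eq.model}
\end{align}
where $W$ is Gaussian white noise. Estimation of $f$ from $Y$ is known as Darcy's problem. It originates in groundwater hydrology and is one of the standard examples of a nonlinear statistical inverse problem (cf.\ Stuart \cite{stuart} and Nickl \cite{nickl}). In this work we determine its minimax rates.

The identification of $f$ from exact data goes back to Richter \cite{richter}, who read \eqref{eq.pde} as a transport equation for $f$ and solved it along the gradient lines of $u.$ Further stability estimates are given by Bonito et al.\ \cite{bonito}. Statistical rates have been obtained by combining a stability estimate with a rate for $u_f,$ see Vollmer \cite{vollmer}, Nickl, van de Geer and Wang \cite{ngw} and Giordano and Nickl \cite{gn}. Koers, Szab\'o and van der Vaart \cite{koers} study plug-in procedures. For $f$ in a Sobolev ball of sufficiently large order $\beta,$ the penalized least squares estimator of \cite{ngw} recovers $u_f$ at the minimax rate and $f$ at the $L^2$-rate $n^{-(\beta-1)/(2\beta+d+2)}.$ As far as we know, this is the fastest available rate for $f,$ and the optimal one has remained open for $d\geq2.$ Nickl and Paternain \cite{np} showed that the gradient lines of $u$ obstruct $\sqrt n$-estimation of many smooth linear functionals of $f.$

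We prove that the optimal exponent under $L^2$-loss is $\beta/(2\beta+d+3).$ It corresponds to the degree of ill-posedness $3/2,$ which has a simple explanation. Smooth the data with bandwidth $h$ and solve the transport equation. Two derivatives fall on the noise, giving a term of size $n^{-1/2}h^{-2-d/2}.$ This term is then integrated along a gradient line, which crosses about $|\nabla u|/h$ independent cells in unit time. The averaging gains a factor $\sqrt{h/|\nabla u|}.$ Moreover, a commutator estimate in the spirit of DiPerna and Lions \cite{dl} and Constantin, E and Titi \cite{cet} shows that the bias is of order $h^\beta$ rather than $h^{\beta-1}.$ Both gains are lost if one passes through a stability estimate in terms of the second derivatives of $u.$

The first gain disappears where $\nabla u$ vanishes. The best bandwidth thus ranges from $n^{-1/(2\beta+d+3)}$ to $n^{-1/(2\beta+d+4)}$ as one approaches the unknown critical set, and it changes again under $L^\infty$-loss. Spatially varying ill-posedness was studied for linear problems by Pensky \cite{pensky}. We treat it as a case of what Schmidt-Hieber \cite{sh} calls the different bandwidth problem, and we use his remedy. In direct regression he keeps the small empirical wavelet coefficients and truncates the largest ones on each resolution level. For unknown smoothness, he shows that the truncation level need not be estimated consistently. It suffices that it does not exceed the order of the signal bound and that the part cut off is of the size of the noise. We apply both ideas to the increments between nonlinear plug-in estimators.

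Section \ref{sec.known} treats known smoothness. Section \ref{sec.adapt} contains the adaptive estimator and the lower bounds. All proofs are collected in Section \ref{sec.proofs}.

{\it Notation:} We write $\|\cdot\|_p$ for the norm of $L^p(\mO),$ $|A|$ for Lebesgue measure and $\partial_\nu$ for the outer normal derivative. The Sobolev and H\"older--Zygmund spaces on $\mO$ are $H^\beta$ and $\mC^\beta=B^\beta_{\infty,\infty}.$ The decreasing rearrangement of $F$ is $F^*(m):=\inf\{\lambda\geq0:|\{|F|>\lambda\}|\leq m\},$ $0<m<|\mO|.$

\section{Estimation for known smoothness}
\label{sec.known}

The parameter spaces are
\begin{align*}
\Theta(\beta,Q)&:=\{f:\|f\|_{\mC^\beta}\leq Q,\ f\geq1/Q\},&&\beta>1,\\
\Theta_2(\beta,Q)&:=\{f:\|f\|_{H^\beta}\leq Q,\ f\geq1/Q\},&&\beta>1+d/2.
\end{align*}
Each of them lies in some $\Theta_0:=\Theta(\beta_0,Q_0)$ with $1<\beta_0<2$ and $\beta_0\leq\beta.$ Fix such a class and an integer $r\geq\beta.$ We use the resolution levels $J_0\leq j\leq J,$ where
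\begin{align*}
2^{J_0}\asymp n^{1/(4r+2d+6)},\qquad 2^J\asymp n^{1/(2\beta_0+d+3)},\qquad h_j:=2^{-j}.
\end{align*}

Take a finite smooth partition of unity $(\chi_l)$ on a neighborhood of $\overline\mO$ and smooth functions $k_l,$ supported in the unit ball, such that $\int k_lP=P(0)$ for all polynomials $P$ of degree at most $2r.$ By supporting $k_l$ near an inward direction, we can ensure that $x+h\operatorname{supp}k_l\subset\mO$ for $x\in\overline\mO\cap\operatorname{supp}\chi_l$ and all small $h.$ Set
\begin{align*}
K_h\varphi(x):=\sum_l\chi_l(x)\int h^{-d}k_l\Big(\frac{y-x}h\Big)\varphi(y)\,dy.
\end{align*}
Replacing $\varphi(y)dy$ by $dY(y)$ and $h$ by $h_j$ gives an estimator $\widehat u_j$ of $u_f.$

For smooth $v$ with $\partial_\nu v>0$ on $\partial\mO,$ the flow $\Phi^v_\tau$ of $-\nabla v$ maps $\overline\mO$ into itself for $\tau\geq0.$ Its Jacobian is $\Lambda^v_\tau(x)=\exp(-\int_0^\tau\Delta v(\Phi^v_sx)\,ds).$ The method of characteristics for $\nabla\cdot(\varphi\nabla v)=F$ leads to the operator
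\begin{align*}
S_vF(x):=\int_0^\infty F(\Phi^v_\tau x)\Lambda^v_\tau(x)\,d\tau.
\end{align*}
The {\it plug-in estimator} on level $j$ is $\widehat f_j:=(S_{\widehat u_j}g)\wedge\log n$ if $\partial_\nu\widehat u_j>0$ on $\partial\mO,$ and $\widehat f_j:=0$ otherwise. Its noise is described by $\sigma_j:=n^{-1/2}h_j^{-2-d/2}$ and the profile
\begin{align*}
\omega_j(m):=\begin{cases}\sqrt{h_j/m},&m\geq h_j,\\[1mm] \sqrt{\log\big(eh_j/(m\vee h_j^2)\big)},&m<h_j.\end{cases}
\end{align*}

\begin{prop}\label{prop.decomp}
There is a constant $\kappa,$ depending only on $\Theta_0,\mO,g$ and the kernels, such that the following holds for large $n,$ uniformly over $f\in\Theta_0.$ On an event $\mT$ with $\P_f(\mT^c)\lesssim1/n,$ we have $\widehat f_j=B_j+N_j$ for $J_0\leq j\leq J,$ where
\begin{itemize}
\item[(i)] for $\beta\leq r,$ $\|B_j-f\|_\infty\lesssim h_j^\beta$ if $f\in\Theta(\beta,Q),$ and $\|B_j-f\|_2\lesssim h_j^\beta$ if $f\in\Theta_2(\beta,Q);$
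\item[(ii)] $N_j^*\leq\kappa\sigma_j\omega_j$ and, for $j>J_0,$ $(N_j-N_{j-1})^*\leq\kappa\sigma_j\omega_j.$
\end{itemize}
\end{prop}

For Sobolev balls and $L^2$-loss, one resolution level is enough.

\begin{thm}\label{thm.sob}
Let $\beta>1+d/2$ and choose $j$ with $2^j\asymp(n/\log n)^{1/(2\beta+d+3)}.$ Then, for every $Q,$
\begin{align*}
\sup_{f\in\Theta_2(\beta,Q)}\E_f\|\widehat f_j-f\|_2\lesssim(n/\log n)^{-\beta/(2\beta+d+3)}.
\end{align*}
For sufficiently large $Q,$ this is the minimax rate in model \eqref{eq.model}.
\end{thm}

Turning to H\"older balls, put $p_*:=(2\beta+d+3)/\beta$ and
\begin{align*}
\psi_{n,p}(\beta):=\begin{cases}
n^{-\beta/(2\beta+d+3)},&1\leq p<p_*,\\
(n/\log n)^{-\beta/(2\beta+d+3)},&p=p_*,\\
n^{-(\beta+1/p)/(2\beta+d+4)},&p_*<p<\infty,\\
(n/\log n)^{-\beta/(2\beta+d+4)},&p=\infty.
\end{cases}
\end{align*}
For $2<p<\infty,$ Proposition \ref{prop.decomp} bounds the risk of $\widehat f_j$ by $h_j^\beta+\sigma_jh_j^{1/p}.$ Whatever the choice of $j,$ this exceeds $\psi_{n,p}(\beta)$ by a power of $n.$ We therefore use all levels. The increments $D_j:=\widehat f_j-\widehat f_{j-1}$ take the place of the empirical wavelet coefficients in \cite{sh}. Their signal part $B_j-B_{j-1}$ is $O(h_j^\beta),$ so larger values are due to noise. Given truncation levels $t_j\geq0,$ define pointwise
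\begin{align}
\widehat f:=\widehat f_{J_0}+\sum_{j=J_0+1}^J\sign(D_j)\big(|D_j|\wedge t_j\big). \label{eq.est}
\end{align}

\begin{thm}\label{thm.known}
Let $\beta>1,$ $Q>0$ and $t_j=Ch_j^\beta$ with $C$ sufficiently large. Then, for every $p\in[1,\infty],$
\begin{align*}
\sup_{f\in\Theta(\beta,Q)}\E_f\|\widehat f-f\|_p\lesssim\psi_{n,p}(\beta).
\end{align*}
For sufficiently large $Q,$ this is the minimax rate in model \eqref{eq.model}.
\end{thm}

\section{Simultaneous adaptation}
\label{sec.adapt}

From now on only $\Theta_0$ and $r$ are given. A large value of $D_j$ on a small set is no evidence of signal, since the noise is itself large near the critical set. We therefore compare the whole ordered profile of $D_j$ with that of the noise. This gives a lower confidence bound for the size of the signal, a one-sided statement in the sense of Donoho \cite{donoho}.

\subsection{Construction of the estimator}

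Use \eqref{eq.est} with
\begin{align}
t_j:=\sup_{0<m<|\mO|}\big(D_j^*(m)-\kappa\sigma_j\omega_j(m)\big)_+, \label{eq.tj}
\end{align}
where $\kappa$ is the constant from Proposition \ref{prop.decomp}, or any larger one.

\begin{thm}\label{thm.main}
The estimator given by \eqref{eq.est} and \eqref{eq.tj} satisfies
\begin{align*}
\sup_{f\in\Theta(\beta,Q)\cap\Theta_0}\E_f\|\widehat f-f\|_p\lesssim\psi_{n,p}(\beta)
\end{align*}
for all $\beta\in[\beta_0,r],$ all $Q>0$ and all $p\in[1,\infty].$
\end{thm}

Thus adaptation costs only a constant factor. The proof uses two properties of the truncation level, which correspond to Proposition 1 in \cite{sh}.

\begin{prop}\label{prop.trunc}
Let $f\in\Theta(\beta,Q)\cap\Theta_0$ with $\beta\leq r.$ On $\mT,$ for all $J_0<j\leq J,$
\begin{itemize}
\item[(i)] $t_j\lesssim h_j^\beta,$
\item[(ii)] $\big((|D_j|-t_j)_+\big)^*\leq\kappa\sigma_j\omega_j.$
\end{itemize}
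The same holds for the deterministic levels of Theorem \ref{thm.known}.
\end{prop}

\subsection{Lower bounds}

The lower bounds are local. For positive $f_0\in C^\infty(\overline\mO)$ and $\delta>0,$ let $\mathcal U(f_0)$ be the set of positive functions $f_0+w$ with $w\in C_c^\infty(\mO)$ and $\|w\|_{\mC^\beta}\leq\delta,$ where $\beta>1.$ Define $\mathcal U_2(f_0)$ in the same way with the $H^\beta$-norm and $\beta>1+d/2.$

\begin{thm}\label{thm.lower}
In model \eqref{eq.model}, the following holds for every $\delta>0.$
\begin{itemize}
\item[(i)] For every $f_0,$ the minimax $L^1$-risks over $\mathcal U(f_0)$ and $\mathcal U_2(f_0)$ are $\gtrsim n^{-\beta/(2\beta+d+3)}.$
\item[(ii)] There is an $f_0,$ depending only on $\mO$ and $g,$ such that the minimax $L^p$-risk over $\mathcal U(f_0)$ is $\gtrsim\psi_{n,p}(\beta)$ for every $p\in[1,\infty],$ and the minimax $L^2$-risk over $\mathcal U_2(f_0)$ is $\gtrsim(n/\log n)^{-\beta/(2\beta+d+3)}.$
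\end{itemize}
\end{thm}

Part (ii) gives the optimality claims in Theorems \ref{thm.sob} and \ref{thm.known}. The least favorable perturbations oscillate across the gradient lines of $u_{f_0}$ and vary slowly along them. For (ii) we construct, in any domain, a coefficient for which $\nabla u_{f_0}$ vanishes on a piece of a hyperplane.

It is often assumed that $f=1$ at or near $\partial\mO,$ as in \cite{ngw,gn}. Our upper bounds apply to such subclasses, and so does part (i) with $f_0=1.$ This gives the exact H\"older rate for $p<p_*$ and the Sobolev rate up to its logarithmic factor. The coefficient constructed for part (ii) need not be constant near the boundary, so we do not claim the remaining lower bounds for these subclasses. The logarithm in Theorem \ref{thm.sob} disappears if $\int|\nabla u_f|^{-1}$ is bounded, see Remark \ref{rem.morse}.

Computing $\widehat f$ requires kernel smoothing, integration of ordinary differential equations and sorting. No non-convex optimization is involved. We have not tried to optimize $\kappa,$ which depends on the a priori class $\Theta_0.$ Sources that change sign and coefficients with $\beta\leq1$ are not covered.

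\section{Appendix}
\label{sec.proofs}

In the proofs of the upper bounds, $f\in\Theta_0,$ $u=u_f,$ $n$ is large and $J_0\leq j\leq J.$ We often drop the index of $h_j,\sigma_j,\omega_j.$ Constants depend on $\beta,Q,p$ only if these occur in the statement, and $c$ denotes small positive constants. The choice of $J_0$ and $J$ gives $h\leq n^{-c}$ and $\sigma\lesssim h^{\beta_0-1/2}.$ Hence
\begin{align}
\sigma\log n\lesssim\sqrt h. \label{eq.small}
\end{align}

\begin{lem}\label{lem.pde}
(i) We have $\|u\|_{\mC^{\beta_0+1}}\lesssim1,$ and $\partial_\nu u\geq c$ on $\partial\mO.$ Further, $\|u\|_{\mC^{\beta+1}}\lesssim1$ on $\Theta(\beta,Q)$ and $\|u\|_{H^{\beta+1}}\lesssim1$ on $\Theta_2(\beta,Q).$

(ii) For all $s>0,$ $|\{|\nabla u|\leq s\}|\lesssim s.$
\end{lem}

\begin{proof}
{\it (i):} The first bound is the Schauder estimate \cite[Theorems 3.7 and 6.6]{gt}. As $g>0,$ the maximum principle and Hopf's lemma give $u<0$ in $\mO$ and $\partial_\nu u>0.$ The latter is uniform, since for $1<\beta'<\beta_0$ the set $\Theta_0$ is relatively compact in $\mC^{\beta'}$ and $f\mapsto u_f$ is continuous from $\mC^{\beta'}\cap\{f\geq1/Q_0\}$ to $C^2.$ The other bounds follow by bootstrapping in $\Delta u=(g-\nabla f\cdot\nabla u)/f.$ Indeed, the inverse Dirichlet Laplacian gains two derivatives in both scales, and $\mC^{\beta-1},$ respectively $H^{\beta-1}$ with $\beta-1>d/2,$ multiplies the spaces of its scale of order in $(0,\beta-1]$ (cf.\ Triebel \cite{triebel}).

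{\it (ii):} We may assume that $s$ is small. If $|\nabla u(x)|\leq s,$ the last identity gives $\partial_i^2u(x)\geq c$ for some $i.$ Extend $u$ to $\mC^{\beta_0+1}(\R^d)$ and cut each line in direction $e_i$ into segments of a small fixed length. On a segment containing such a point, $\partial_i^2u\geq c/2.$ There $|\partial_iu|\leq s$ holds on a set of length at most $4s/c.$ Fubini's theorem and summation over $i$ give the claim.
\end{proof}

Differentiation shows that for $\varphi\in C^1(\overline\mO),$
\begin{align}
\frac d{d\tau}\big[\varphi(\Phi^v_\tau)\Lambda^v_\tau\big]=-\big(\nabla\cdot(\varphi\nabla v)\big)(\Phi^v_\tau)\Lambda^v_\tau. \label{eq.char}
\end{align}
Let $T_vF:=\int_0^1F(\Phi^v_\tau)\Lambda^v_\tau\,d\tau.$ Since $\Lambda^v_{k+\tau}=\Lambda^v_\tau(\Phi^v_k)\Lambda^v_k,$
\begin{align}
S_vF=\sum_{k\geq0}(T_vF)(\Phi^v_k)\Lambda^v_k. \label{eq.steps}
\end{align}

\begin{lem}\label{lem.flow}
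If $v$ is smooth and $\|v-u\|_{C^2}$ is smaller than a suitable constant, then $\partial_\nu v>0$ and $\Lambda^v_\tau\lesssim e^{-c\tau}.$ Moreover, $S_v(\nabla\cdot(\varphi\nabla v))=\varphi$ for $\varphi\in C^1(\overline\mO),$ and $S_v,T_v$ are uniformly bounded on $L^2$ and on $L^\infty.$
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{lem.pde}. We have $\nabla\cdot(f\nabla v)\geq g/2\geq cf,$ so \eqref{eq.char} with $\varphi=f$ gives $f(\Phi^v_\tau)\Lambda^v_\tau\leq fe^{-c\tau}.$ Integrating \eqref{eq.char} over $(0,\infty)$ now yields the inversion formula. By a change of variables, $\|F(\Phi^v_\tau)\Lambda^v_\tau\|_q\leq\|\Lambda^v_\tau\|_\infty^{1-1/q}\|F\|_q,$ which is integrable in $\tau$ for $q\in\{2,\infty\}.$
\end{proof}

Write $\langle\varphi\rangle_x:=h^{-d}\int_{B(x,h)\cap\mO}|\varphi|.$ The operator $K_h$ reproduces polynomials of degree at most $2r.$ By the Leibniz rule, for each multi-index $\alpha,$
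\begin{align}
|\partial^\alpha K_h\varphi(x)|\lesssim h^{-|\alpha|}\langle\varphi\rangle_x,\qquad
|\partial^\alpha K_h\varphi(x)-K_h\partial^\alpha\varphi(x)|\lesssim h^{1-|\alpha|}\langle\varphi\rangle_x. \label{eq.kernel}
\end{align}
Put $f_j:=K_hf$ and $u_j:=K_hu.$ Subtracting Taylor polynomials in \eqref{eq.kernel} gives
\begin{align}
\|u_j-u\|_{C^k}\lesssim h^{\beta_0+1-k}\ \ (k\leq2),\qquad \|f_j\|_{C^1}+h\|f_j\|_{C^2}+h\|u_j\|_{C^3}\lesssim1. \label{eq.smooth}
\end{align}

\begin{lem}\label{lem.bias}
Let $R_j:=\nabla\cdot(f_j\nabla u_j)-g$ and $\beta\leq r.$ Then $\|f_j-f\|_q+\|R_j\|_q\lesssim h^\beta,$ with $q=\infty$ on $\Theta(\beta,Q)$ and $q=2$ on $\Theta_2(\beta,Q).$
\end{lem}

\begin{proof}
Define
\begin{align*}
e(x):=\min_{P,\widetilde P}\big(\langle f-P\rangle_x+\langle\nabla u-\nabla\widetilde P\rangle_x+h^{-1}\langle u-\widetilde P\rangle_x\big),
\end{align*}
where $P,\widetilde P$ are polynomials of degree at most $r+1.$ Extend $f$ and $u$ to $\R^d$ and split them by a smooth frequency cutoff at $1/h$ as $f=f'+f''$ and $u=u'+u''.$ By Lemma \ref{lem.pde},
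\begin{align*}
\|f''\|_q+\|\nabla u''\|_q+h^{-1}\|u''\|_q+h^{r+2}\|\nabla^{r+2}f'\|_q+h^{r+1}\|\nabla^{r+2}u'\|_q\lesssim h^\beta.
\end{align*}
The Bramble--Hilbert lemma for $f',u'$ on $B(x,h)$ yields $\|e\|_q\lesssim h^\beta.$ Taylor's formula for $f'$ yields $\|f_j-f\|_q\lesssim h^\beta.$ As $\|K_hg-g\|_\infty\lesssim h^\beta,$ it remains to show
\begin{align}
|\nabla\cdot(f_j\nabla u_j)(x)-K_hg(x)|\lesssim e(x). \label{eq.comm}
\end{align}

Fix $x,$ take minimizing polynomials and put $\rho:=f-P,$ $\widetilde\rho:=u-\widetilde P,$ $a:=f(x),$ $b:=\nabla u(x).$ Since $f\in C^1$ and $u\in C^2,$ we have $e=e(x)\lesssim h.$ The set $B(x,h)\cap\mO$ contains a ball of radius $ch.$ By equivalence of norms on polynomials, $|P-a|+|\nabla\widetilde P-b|\lesssim h$ and $|\nabla P|+|\nabla^2\widetilde P|\lesssim1$ on this set. By \eqref{eq.kernel}, at the point $x,$
\begin{align*}
|K_h\rho|+|\nabla K_h\widetilde\rho|\lesssim e,\qquad|\nabla K_h\rho|+|\Delta K_h\widetilde\rho|\lesssim e/h.
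\end{align*}
Inserting $f_j=P+K_h\rho$ and $u_j=\widetilde P+K_h\widetilde\rho,$ we obtain at $x,$
\begin{align}
\nabla f_j\cdot\nabla u_j+f_j\Delta u_j=\nabla\cdot(P\nabla\widetilde P)+b\cdot\nabla K_h\rho+a\Delta K_h\widetilde\rho+O(e). \label{eq.expand}
\end{align}
On the other hand, $f\nabla u=P\nabla\widetilde P+b\rho+a\nabla\widetilde\rho+E,$ where $E:=(\nabla u-b)\rho+(P-a)\nabla\widetilde\rho$ satisfies $\langle E\rangle_x\lesssim he.$ Taking the divergence and applying $K_h$ gives
\begin{align*}
K_hg=\nabla\cdot(P\nabla\widetilde P)+b\cdot K_h\nabla\rho+aK_h\Delta\widetilde\rho+K_h(\nabla\cdot E).
\end{align*}
By \eqref{eq.kernel}, this differs from \eqref{eq.expand} by $O(e)$ at $x,$ which proves \eqref{eq.comm}.
\end{proof}

\begin{lem}\label{lem.noise}
Let $\xi:=\widehat u_j-u_j$ and $F_j:=\nabla\cdot(f_j\nabla\xi).$ With probability $1-O(n^{-2}\log n),$
\begin{align}
\|\partial^\alpha\xi\|_\infty\lesssim\sigma h^{2-|\alpha|}\sqrt{\log n}\quad\text{for }|\alpha|\leq3, \label{eq.xi}
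\end{align}
and, for all measurable $A\subset\mO,$
\begin{align}
\int_A|T_{\widehat u_j}F_j|\lesssim\sigma|A|\,\omega(|A|). \label{eq.sets}
\end{align}
\end{lem}

\begin{proof}
The Gaussian field $\partial^\alpha\xi$ has standard deviation $\lesssim\sigma h^{2-|\alpha|},$ and its gradient has standard deviation $\lesssim\sigma h^{1-|\alpha|}.$ Dudley's entropy bound and Gaussian concentration \cite[Chapter 2]{ginenickl} give \eqref{eq.xi} with probability $1-O(n^{-2}).$ On this event, \eqref{eq.small} and \eqref{eq.smooth} show that Lemma \ref{lem.flow} applies to $u_j$ and $\widehat u_j,$ and that
\begin{align}
\|F_j\|_\infty+h\|\nabla F_j\|_\infty\lesssim\sigma\sqrt{\log n}. \label{eq.F}
\end{align}

{\it Passing to a deterministic flow.} Functions in $C^1(\overline\mO)$ are Lipschitz, as $\mO$ is smooth. For $\tau\leq1,$ Gronwall's inequality and \eqref{eq.xi} give $|\Phi^{\widehat u_j}_\tau-\Phi^{u_j}_\tau|\lesssim h\sigma\sqrt{\log n}.$ With \eqref{eq.smooth} this implies $|\Lambda^{\widehat u_j}_\tau-\Lambda^{u_j}_\tau|\lesssim\sigma\sqrt{\log n}.$ Let $G:=T_{u_j}F_j,$ a centered Gaussian field. By \eqref{eq.F} and \eqref{eq.small}, on the event \eqref{eq.xi},
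\begin{align}
\|T_{\widehat u_j}F_j-G\|_\infty\lesssim\sigma^2\log n\lesssim\sigma\sqrt h. \label{eq.lin}
\end{align}
Since $\omega\gtrsim\sqrt h$ on $(0,|\mO|],$ it suffices to prove \eqref{eq.sets} for $G.$

{\it The variance of $G.$} We have $F_j(x)=\int\Gamma(x,y)\,dW(y)$ with
\begin{align}
|\Gamma(x,y)|\lesssim\sigma h^{-d/2}\mathbf 1(|x-y|\leq h). \label{eq.Gamma}
\end{align}
Thus $|\operatorname{Cov}(F_j(x),F_j(x'))|\lesssim\sigma^2\mathbf 1(|x-x'|\leq2h).$ The curve $\gamma(\tau)=\Phi^{u_j}_\tau x$ satisfies $|\gamma''|\lesssim|\gamma'|.$ Its speed on $[0,1]$ is therefore comparable to $s:=|\nabla u_j(x)|,$ and $|\gamma(\tau)-\gamma(\tau')|\gtrsim s|\tau-\tau'|$ whenever $|\tau-\tau'|\leq c.$ Splitting $[0,1]$ into intervals of length $c,$ we see that $\gamma$ spends time $\lesssim1\wedge(h/s)$ in any ball of radius $2h.$ As $|\nabla u_j-\nabla u|\lesssim h,$
\begin{align}
\operatorname{Var}G(x)\lesssim\frac{\sigma^2h}{h+|\nabla u(x)|}. \label{eq.var}
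\end{align}
Lemma \ref{lem.pde} (ii) implies $\int e^{-a|\nabla u|}\lesssim1/a$ for $a>0.$ Hence, for all $\lambda>0,$
\begin{align}
\E\big|\{|G|>\lambda\sigma\}\big|\leq2\int_\mO e^{-c\lambda^2(1+|\nabla u|/h)}\lesssim h\lambda^{-2}e^{-c\lambda^2}. \label{eq.tail}
\end{align}

{\it Concentration.} Put $M(m):=\sup_{|A|\leq m}\int_A|G|.$ For $m<h^{3/2},$ we have $\omega(m)\gtrsim\sqrt{\log n},$ and $M(m)\lesssim\sigma m\omega(m)$ follows from \eqref{eq.F}. Let $m\geq h^{3/2}.$ Since $M(m)\leq m\lambda\sigma+\int(|G|-\lambda\sigma)_+,$ integration of \eqref{eq.tail} gives
\begin{align*}
\E M(m)\lesssim\sigma\big(m\lambda+h\lambda^{-1}e^{-c\lambda^2}\big)\lesssim\sigma m\omega(m),
\end{align*}
where $\lambda$ is taken to be a large multiple of $\omega(m).$ The variable $M(m)$ is the supremum of the Gaussian variables $\int\varphi G$ over $|\varphi|\leq\mathbf 1_A,$ $|A|\leq m.$ By \eqref{eq.Gamma} and Young's inequality, the integral operator with kernel $\Gamma$ has norm $\lesssim\sigma h^{d/2}$ on $L^2.$ As $T_{u_j}$ is bounded on $L^2$ and $d\geq2,$ these variables have variance $\lesssim\sigma^2mh^2.$ By Gaussian concentration, with probability at least $1-n^{-2},$
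\begin{align*}
M(m)\lesssim\sigma m\omega(m)+\sigma\sqrt{mh^2\log n}\lesssim\sigma m\omega(m).
\end{align*}
The last step uses $h^2\log n\lesssim h^{3/2}\leq m\wedge h\leq m\omega^2(m).$ A union bound over $O(\log n)$ dyadic values of $m$ and monotonicity of $M$ complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.decomp}]
Let $\mT$ be the event on which the conclusions of Lemma \ref{lem.noise} hold for all $j.$ Then $\P_f(\mT^c)\lesssim1/n.$ On $\mT,$ Lemma \ref{lem.flow} gives $S_{\widehat u_j}g\lesssim1,$ so $\widehat f_j=S_{\widehat u_j}g$ for large $n.$ Since $\nabla\cdot(f_j\nabla\widehat u_j)=g+R_j+F_j,$ the inversion formula yields
\begin{align*}
\widehat f_j=B_j+N_j,\qquad B_j:=f_j-S_{\widehat u_j}R_j,\qquad N_j:=-S_{\widehat u_j}F_j.
\end{align*}
Part (i) follows from Lemmas \ref{lem.flow} and \ref{lem.bias}.

For (ii), let $A\subset\mO$ and $A_k:=\Phi^{\widehat u_j}_k(A),$ so that $|A_k|\lesssim e^{-ck}|A|.$ The function $\omega$ is nonincreasing and $\sqrt m\,\omega(m)$ is nondecreasing. Therefore $|A_k|\omega(|A_k|)\lesssim e^{-ck/2}|A|\omega(|A|).$ By \eqref{eq.steps}, a change of variables and \eqref{eq.sets},
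\begin{align*}
\int_A|N_j|\leq\sum_{k\geq0}\int_{A_k}|T_{\widehat u_j}F_j|\lesssim\sigma_j|A|\,\omega_j(|A|).
\end{align*}
The same bound holds for $N_j-N_{j-1},$ because $\sigma_{j-1}\omega_{j-1}\lesssim\sigma_j\omega_j.$ It remains to use $F^*(m)\leq m^{-1}\sup_{|A|=m}\int_A|F|.$
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm.sob}]
The chosen level lies in $[J_0,J]$ for large $n.$ On $\mT,$
\begin{align*}
\|N_j\|_2^2\lesssim\sigma^2\int_0^{|\mO|}\omega^2\lesssim\sigma^2h\log n=\frac{\log n}{nh^{d+3}}\asymp h^{2\beta},
\end{align*}
and $\|B_j-f\|_2\lesssim h^\beta.$ The event $\mT^c$ contributes $O(n^{-1}\log n)$ to the risk.
\end{proof}

\begin{rem}\label{rem.morse}
On $\mT,$ \eqref{eq.steps} and \eqref{eq.lin} give $\|N_j\|_2\lesssim\|G\|_2+\sigma\sqrt h.$ By \eqref{eq.var}, $\E\|G\|_2^2\lesssim\sigma^2h\int|\nabla u|^{-1}.$ Over subsets of $\Theta_2(\beta,Q)$ on which this integral is bounded, the choice $2^j\asymp n^{1/(2\beta+d+3)}$ thus attains the rate $n^{-\beta/(2\beta+d+3)}.$ The integral is finite if all critical points of $u$ are nondegenerate.
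\end{rem}

\begin{proof}[Proof of Proposition \ref{prop.trunc}]
On $\mT,$ we have $D_j^*\leq\|B_j-B_{j-1}\|_\infty+\kappa\sigma_j\omega_j.$ Hence the level \eqref{eq.tj} satisfies $t_j\leq\|B_j-B_{j-1}\|_\infty\lesssim h_j^\beta.$ The rearrangement in (ii) equals $(D_j^*-t_j)_+,$ which is at most $\kappa\sigma_j\omega_j$ by definition of $t_j.$ For large $C,$ the deterministic level $Ch_j^\beta$ exceeds \eqref{eq.tj} on $\mT,$ and so it satisfies (ii) as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main} and of the upper bound in Theorem \ref{thm.known}]
As $|\widehat f|\lesssim\log^2n,$ the event $\mT^c$ is negligible. On $\mT,$
\begin{align*}
|\widehat f-f|\leq|N_{J_0}|+|B_J-f|+\sum_{j=J_0+1}^J\varepsilon_j,
\end{align*}
where $\varepsilon_j:=|\sign(D_j)(|D_j|\wedge t_j)-(B_j-B_{j-1})|.$ By the choice of $J_0$ and $J,$ the first two terms are uniformly $\lesssim\sigma_{J_0}\sqrt{\log n}+h_J^\beta\lesssim n^{-\beta/(2\beta+d+3)}\lesssim\psi_{n,p}(\beta).$ Further,
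\begin{align*}
\varepsilon_j\leq t_j+|B_j-B_{j-1}|\qquad\text{and}\qquad\varepsilon_j\leq|N_j-N_{j-1}|+(|D_j|-t_j)_+.
\end{align*}
The two propositions and the inequality $(F+G)^*(m)\leq F^*(m/2)+G^*(m/2)$ show that, for a constant $C',$
\begin{align}
\varepsilon_j\leq b_j:=C'h_j^\beta,\qquad\varepsilon_j^*\lesssim\sigma_j\omega_j. \label{eq.two}
\end{align}

{\it $L^\infty$-risk:} By \eqref{eq.two}, $\sum_j\varepsilon_j\lesssim\sum_j\min(h_j^\beta,\sigma_j\sqrt{\log n})\lesssim\psi_{n,\infty}(\beta).$

{\it $L^p$-risk for $p<\infty$:} Since $p_*>2$ and $\mO$ is bounded, we may assume $p>2.$ Choose $q\in(2,p)$ so close to $p$ that $q(2\beta+d+4)/2>\beta p+1.$ At a fixed point, put $Z^p:=\sum_jb_j^{p-q}\varepsilon_j^q.$ Then $\varepsilon_j\leq\min(b_j,Z(Z/b_j)^{p/q-1}).$ As $(b_j)$ is geometric, $\sum_j\varepsilon_j\lesssim Z.$

We have $\omega_j(m)\leq\sqrt{h_j/m}$ for all $m,$ and $\int\omega_j^q\lesssim h_j.$ Thus \eqref{eq.two} gives $\int\varepsilon_j^q\lesssim\min(b_j^q,\,b_j^{q-2}\sigma_j^2h_j,\,\sigma_j^qh_j).$ With $z_j:=\sigma_j/h_j^\beta=(nh_j^{2\beta+d+4})^{-1/2},$ we obtain
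\begin{align*}
\Big\|\sum_j\varepsilon_j\Big\|_p^p\lesssim\sum_jh_j^{\beta p}\min\big(1,\ h_jz_j^2,\ h_jz_j^q\big).
\end{align*}
Let $h_-:=n^{-1/(2\beta+d+3)}$ and $h_+:=n^{-1/(2\beta+d+4)}.$ The levels with $h_j\leq h_-$ contribute $O(h_-^{\beta p}).$ By the choice of $q,$ those with $h_j\geq h_+$ contribute $O(h_+^{\beta p+1}).$ In between, the summand is at most $h_j^{\beta(p-p_*)}/n,$ which equals $h_-^{\beta p}$ at $h_-$ and $h_+^{\beta p+1}$ at $h_+.$ The total is therefore $O(h_-^{\beta p})$ for $p<p_*,$ $O(n^{-1}\log n)$ for $p=p_*$ and $O(h_+^{\beta p+1})$ for $p>p_*.$ In each case this is $O(\psi_{n,p}^p(\beta)).$
\end{proof}

The next lemma provides the coefficient for Theorem \ref{thm.lower} (ii).

\begin{lem}\label{lem.valley}
There is a positive $f_0\in C^\infty(\overline\mO)$ such that, in suitable Cartesian coordinates centered at a point of $\mO,$ $u_{f_0}=\mathrm{const}+c_0x_1^2$ near the origin, with $c_0>0.$
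\end{lem}

\begin{proof}
{\it The solution.} Let $v$ solve \eqref{eq.pde} with $f=1.$ By Hopf's lemma there is an $\ell>0$ such that $\nabla v\neq0$ on $\Omega:=\{v\geq-\ell\}.$ Pick $x_0\in\mO$ with $v(x_0)>-\ell.$ With a cutoff supported in $B(x_0,2\rho),$ replace $v$ on $B(x_0,\rho)$ by its affine Taylor polynomial at $x_0.$ This changes the gradient by $O(\rho),$ so for small $\rho$ no critical point is created. In rotated and rescaled coordinates $y,$ the new function equals $v(x_0)+\rho|\nabla v(x_0)|y_2$ on the unit ball. On this ball, replace $y_2$ by
\begin{align*}
U(y):=y_2+\epsilon y_1^2\zeta(y)-\eta(y_1,y_3,\ldots,y_d)\theta(y_2),
\end{align*}
and call the result $u_0.$ The smooth functions are chosen as follows.
\begin{itemize}
\item $\zeta$ has compact support in the open unit ball and equals one on $B(0,1/2).$ The constant $\epsilon>0$ is so small that $|\partial_2(\epsilon y_1^2\zeta)|<1.$
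\item $\eta$ and $\theta$ vanish at distance $\geq1/4$ from the origin, $0\leq\eta\leq1,$ $\theta'\leq1$ and $\theta(0)=0.$
\item $\{\eta=1\}$ is a closed ball and $\{\theta'=1\}$ is a closed interval, both centered at zero and of positive radius.
\end{itemize}
Then $\partial_2U>0$ outside the cylinder $\{\eta=1,\theta'=1\},$ and $U=\epsilon y_1^2$ on it. The cylinder is the closure of its interior. Hence every critical point of $u_0$ in $\Omega$ has Hessian $2c_0e_1e_1^\top$ with the same $c_0>0.$ For small $\rho,$ we also have $\{u_0\geq-\ell\}=\Omega.$

{\it The coefficient.} Let $\Phi_\tau,\Lambda_\tau$ be the flow and the Jacobian belonging to $u_0.$ The function $F:=g-\Delta u_0$ is supported in $\Omega.$ Put $f_0:=1+S_{u_0}F.$ We show that the defining integral converges in every $C^k.$

The integrand and its derivatives vanish at $(x,\tau)$ unless $\Phi_\tau x\in\Omega.$ In that case the trajectory lies in $\Omega$ up to time $\tau,$ because $u_0$ decreases along it. Fix $\epsilon'>0.$ By compactness there is an $s>0$ such that $\nabla^2u_0\geq-\epsilon'I$ and $\Delta u_0\geq c_0$ on $\Omega\cap\{|\nabla u_0|\leq s\}.$ Since $\frac d{d\tau}u_0(\Phi_\tau)=-|\nabla u_0|^2(\Phi_\tau),$ the trajectory spends time at most $2\|u_0\|_\infty/s^2$ outside this set. Consequently $\Lambda_\tau(x)\lesssim e^{-c_0\tau},$ and the linearized flow between times $\tau_1\leq\tau_2\leq\tau$ has norm $\lesssim e^{\epsilon'(\tau_2-\tau_1)}.$ Differentiating the flow equation and using variation of constants, we find by induction that the derivatives of order at most $k$ of $\Phi_\tau$ and $\log\Lambda_\tau$ at $x$ are $O(e^{C_k\epsilon'\tau}),$ with $C_k$ independent of $\epsilon'.$ As $\epsilon'$ is arbitrary, $\|F(\Phi_\tau)\Lambda_\tau\|_{C^k}\lesssim e^{-c_0\tau/2}.$ Thus $f_0$ is smooth.

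By the flow property,
\begin{align*}
f_0(\Phi_\tau)\Lambda_\tau=\Lambda_\tau+\int_\tau^\infty F(\Phi_{\tau'})\Lambda_{\tau'}\,d\tau'.
\end{align*}
Differentiating at $\tau=0$ and using \eqref{eq.char} gives $\nabla\cdot(f_0\nabla u_0)=\Delta u_0+F=g.$ By \eqref{eq.char} again, the left-hand side of the display is strictly decreasing in $\tau.$ The right-hand side has a nonnegative lower limit as $\tau\to\infty.$ Hence $f_0>0,$ and $u_0=u_{f_0}.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lower}]
Write $u_0=u_{f_0}.$ We use fixed smooth coordinates $y=(y_1,y')$ on a box with compact closure in $\mO,$ in which the vector field $\nabla u_0$ equals $c_1y_1\partial_{y_1}$ for some $c_1>0.$ For (ii), Lemma \ref{lem.valley} provides such coordinates with $y_1$ ranging over a neighborhood of zero. For (i), straighten the field to $\partial_\tau$ near a non-critical point and put $y_1=e^{c_1\tau}.$ If $c_1$ is large, the range of $y_1$ contains $[1,2].$

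{\it Perturbations.} Fix nonzero $\chi\in C_c^\infty((1,2))$ and $\Psi\in C_c^\infty((0,1)^{d-1}).$ For $0<h\leq s,$ $a>0$ and $z\in\mathbb Z^{d-1},$ let
\begin{align*}
V:=a\,\chi(y_1/s)\,\Psi(y'/h-z),\qquad w:=h^2\partial_{y_2}^2V.
\end{align*}
Then $\|w\|_{C^k}\lesssim ah^{-k}$ and $\|w\|_p^p\asymp a^psh^{d-1}.$ If $[s,2s]$ lies in the range of $y_1,$ there are $\asymp h^{1-d}$ such functions in the box, with disjoint supports. With $\varrho$ the Jacobian of the coordinates,
\begin{align*}
\nabla\cdot(w\nabla u_0)=c_1h^2\partial_{y_2}^2\big[\partial_{y_1}(y_1V)\big]+c_1y_1(\partial_{y_1}\log\varrho)\,h^2\partial_{y_2}^2V.
\end{align*}
Both $V$ and $\partial_{y_1}(y_1V)$ have $C^k$-norm $\lesssim ah^{-k}.$ Returning to the original coordinates and moving smooth factors inside the derivatives, we get
\begin{align}
\nabla\cdot(w\nabla u_0)=h^2\sum_{|\alpha|\leq2}\partial^\alpha H_\alpha,\qquad\operatorname{supp}H_\alpha\subset\operatorname{supp}V,\qquad\|H_\alpha\|_{C^k}\lesssim ah^{-k}. \label{eq.H}
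\end{align}

Let $\delta_1,\eta>0$ be small constants. We use five families $(w_i)_{i\in I},$ each containing all admissible $z$ for the listed values of $s.$
\begin{center}
\begin{tabular}{llll}
&$s$&$h$&$a$\\ \hline
(a)&fixed&$n^{-1/(2\beta+d+3)}$&$\delta_1h^\beta$\\
(b)&$s=h$&$n^{-1/(2\beta+d+4)}$&$\delta_1h^\beta$\\
(c)&dyadic in $[n^{-2\eta},n^{-\eta}]$&$(ns)^{-1/(2\beta+d+3)}$&$\delta_1h^\beta$\\
(d)&dyadic in $[n^{-2\eta},n^{-\eta}]$&$(n/\log n)^{-1/(2\beta+d+3)}$&$\delta_1h^\beta(s\log n)^{-1/2}$\\
(e)&$s=h$&$(n/\log n)^{-1/(2\beta+d+4)}$&$\delta_1h^\beta$
\end{tabular}
\end{center}
Within each family the supports are disjoint. Denote the parameters of $w_i$ by $s_i,h_i,a_i.$ Since $\beta>1,$ we can fix $\eta$ and $\epsilon\in(0,1)$ so small that, for large $n,$ $h_i\leq s_i$ and
\begin{align}
\max_ia_ih_i^{1-\epsilon}\leq\min_ih_i^2. \label{eq.gap}
\end{align}

For $\vartheta\in\{0,1\}^I,$ put $f_\vartheta:=f_0+\sum_i\vartheta_iw_i$ and $u_\vartheta:=u_{f_\vartheta}.$ Except in (d), $\|f_\vartheta-f_0\|_{\mC^\beta}\lesssim\delta_1.$ Indeed, for any $\lambda\in(0,1)$ and an integer $k>\beta,$ the terms with $h_i\leq\lambda$ have a sum of supremum norm $\lesssim\delta_1\lambda^\beta,$ and the others have a sum of $C^k$-norm $\lesssim\delta_1\lambda^{\beta-k}.$ In (a) and (d), $\|f_\vartheta-f_0\|_{H^k}\lesssim\delta_1h^{\beta-k}$ for all integers $k\geq0,$ and so $\|f_\vartheta-f_0\|_{H^\beta}\lesssim\delta_1$ by interpolation. For small $\delta_1,$ the $f_\vartheta$ thus belong to the required sets. They are bounded in $C^1$ and bounded away from zero.

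{\it Information bound.} The difference $u_\vartheta-u_0$ vanishes on $\partial\mO$ and solves
\begin{align*}
\nabla\cdot\big(f_\vartheta\nabla(u_\vartheta-u_0)\big)=-\sum_i\vartheta_i\nabla\cdot(w_i\nabla u_0).
\end{align*}
By \eqref{eq.H}, the right-hand side is $\nabla\cdot E_1+E_0$ with $\|E_1\|_{\mC^\epsilon}+\|E_0\|_\infty\lesssim\max_ia_ih_i^{1-\epsilon}.$ These norms bound the $C^1$-norm of the solution \cite[Theorems 8.16 and 8.33]{gt}. With \eqref{eq.gap},
\begin{align}
\|\nabla(u_\vartheta-u_0)\|_\infty\lesssim\min_ih_i^2. \label{eq.grad}
\end{align}
Now suppose that $f_\vartheta-f_{\vartheta'}=w_i$ and let $v:=u_\vartheta-u_{\vartheta'}.$ Then
\begin{align*}
\nabla\cdot(f_\vartheta\nabla v)=-\nabla\cdot(w_i\nabla u_0)-\nabla\cdot\big(w_i\nabla(u_{\vartheta'}-u_0)\big).
\end{align*}
Let $\varphi$ solve $\nabla\cdot(f_\vartheta\nabla\varphi)=v$ with zero boundary values, so that $\|\varphi\|_{H^2}\lesssim\|v\|_2$ \cite[Theorem 8.12]{gt}. Test the last display against $\varphi$ and integrate by parts. By \eqref{eq.H} and \eqref{eq.grad}, $\|v\|_2^2\lesssim h_i^2a_i(s_ih_i^{d-1})^{1/2}\|\varphi\|_{H^2}.$ The Kullback--Leibler divergence between the two laws is therefore
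\begin{align}
\tfrac n2\|v\|_2^2\lesssim na_i^2s_ih_i^{d+3}. \label{eq.KL}
\end{align}
This is $O(\delta_1^2)$ in (a)--(d) and $O(\delta_1^2\log n)$ in (e).

{\it Finite $p$:} Use one of the families (a)--(d). Given an estimator $\widetilde f,$ let $\widetilde\vartheta_i\in\{0,1\}$ minimize the $L^p$-distance between $\widetilde f$ and $f_0+\widetilde\vartheta_iw_i$ on the support of $w_i.$ Then
\begin{align*}
2^p\|\widetilde f-f_\vartheta\|_p^p\geq X:=\sum_i\|w_i\|_p^p\mathbf 1(\widetilde\vartheta_i\neq\vartheta_i),\qquad X\leq\Sigma:=\sum_i\|w_i\|_p^p.
\end{align*}
As in Assouad's lemma \cite[Section 2.7]{tsyb}, \eqref{eq.KL} implies that $\widetilde\vartheta_i\neq\vartheta_i$ has probability at least $c$ under the uniform prior on $\vartheta.$ Hence $\E X^{1/p}\geq\Sigma^{1/p-1}\E X\geq c\Sigma^{1/p},$ and the minimax risk is $\gtrsim\Sigma^{1/p}.$ Finally, $\Sigma\asymp\sum_ssa^p,$ which gives
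\begin{align*}
&\text{(a)}\quad\Sigma^{1/p}\asymp n^{-\beta/(2\beta+d+3)},&&\text{(b)}\quad\Sigma^{1/p}\asymp n^{-(\beta+1/p)/(2\beta+d+4)},\\
&\text{(c)}\quad\Sigma\asymp n^{-1}\log n\ \text{ for }p=p_*,&&\text{(d)}\quad\Sigma^{1/2}\asymp(n/\log n)^{-\beta/(2\beta+d+3)}\ \text{ for }p=2.
\end{align*}
This proves (i) and all statements in (ii) with $p<\infty.$

{\it $p=\infty$:} Take the hypotheses $f_0$ and $f_0+w_i,$ $i\in I,$ from family (e). They are separated by a multiple of $h^\beta=\psi_{n,\infty}(\beta)$ in $L^\infty.$ As $d\geq2,$ we have $\log|I|\gtrsim\log n.$ For small $\delta_1,$ \eqref{eq.KL} bounds their divergences from $f_0$ by $\frac1{10}\log|I|.$ The lower bound now follows from \cite[Theorem 2.5]{tsyb}.
\end{proof}

\end{document}
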